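\documentclass[a4paper,oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\map}{\mathbf{m}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Dd}{\mathsf{D}}
\newcommand{\Uu}{\mathsf{U}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Rigidity percolation on the uniform infinite planar map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a graph rigid if it contains two edge-disjoint spanning trees. We prove that the uniform infinite planar map (UIPM) is critical for this form of rigidity percolation, and we compute its one-arm exponent. All rigid components are finite, and the component of the root has perimeter $k$ with probability of order $k^{-1/2-\gamma}$, where $\gamma=0.81338\ldots$ solves an explicit trigonometric equation involving the angle $\arccos(1/4)$. We also obtain the perimeter and size exponents of rigid components in finite maps. Through the KPZ formula, these results predict the Euclidean dimension $1.8628\ldots$
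\end{abstract}

\section{Introduction}

\subsection{Background and motivations}

One reason for studying a planar model on random maps is that it may be solvable there. The Knizhnik--Polyakov--Zamolodchikov (KPZ) formula \cite{KPZ} then predicts its exponents on regular lattices. For Bernoulli percolation, this program has gone very far. Following Angel \cite{An}, M\'enard and Nolin \cite{MN} constructed the uniform infinite planar map (UIPM) and proved that its bond percolation threshold is $1/2$, as its self-duality suggests. Many exponents have since been found on random maps \cite{BCM,CR,GMS,Me}, and the link with Liouville quantum gravity has been established for triangulations \cite{HS}. The monochromatic arm exponents, unknown for a long time, have now been determined as well \cite{NQSZ,Cai}.

Much less is known about \emph{rigidity percolation}, where clusters are required to be mechanically rigid instead of connected \cite{Th,FS}. Rigidity is not local: one new edge can lock together arbitrarily many distant components. Simulations indicate that in two dimensions it has its own universality class \cite{JT,MD,Lu}, which appears to be conformally invariant \cite{JB}. Rigorous work has dealt with existence and uniqueness of infinite components \cite{Ho,Ha} and with mean-field graphs \cite{KMT}. We know of no published derivation of a planar rigidity exponent.

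\bigskip

We use the simplest notion of planar rigidity. Give each vertex of a finite graph a velocity in $\mathbb R^2$ and each edge a generic direction, and require the velocities at the two ends of an edge to agree in that direction. The graph is \emph{rigid} if this forces all velocities to be equal. With $\mathbb R$ in place of $\mathbb R^2$, this would be connectivity. A graph is rigid if and only if it contains two edge-disjoint spanning trees \cite{Wh}, and we take this as the definition. Loops and multiple edges are allowed, and a graph with one vertex is rigid. The \emph{rigid component} of a vertex is the union of the finite rigid subgraphs containing it. In a finite graph, these components are also the clusters of the largest ground state of the self-dual random-cluster model with $q=\infty$, a model studied numerically with random couplings in \cite{JRI}.

A map with $E$ edges and $V$ vertices has $E-2(V-1)$ constraints in excess, and planar duality changes the sign of this number. The UIPM, which is the local limit of uniform rooted maps with $n$ edges, is therefore self-dual for rigidity, with no edge removed. It is natural to ask whether it is critical and, if so, with which exponents.

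\subsection{Organization of the paper and main results}

In Section \ref{tools}, we decompose a map into nested components, as is done for loop models and percolation in \cite{BBG,BCM}. The new difficulty is to count rigid maps. We do this by viewing the decomposition as a Birkhoff factorization, in the sense of Connes and Kreimer \cite{CK}, of the Burgers flow. The way we perform the factorization is inspired by the twistor treatment of dispersionless integrable systems \cite{TT}.

In Section \ref{bvp}, we turn the resulting equations into a nonlinear boundary value problem, and follow its solution up to the critical edge weight, where a corner forms. In Section \ref{corner}, we prove that this corner has a definite angle. This is a question of the same kind as Stokes' conjecture on extreme waves \cite{AFT}, and we settle it with a Lyapunov function. The exponents are derived in Section \ref{exponents}.

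\bigskip

Let $\theta_*=\arccos(1/4)$, and let $\gamma=0.81338\ldots$ be the unique solution in $(0,0.9)$ of
\begin{equation}\label{gamma}
\sin\big(\gamma(\pi+\theta_*)\big)\sin(2\gamma\theta_*)+\gamma\sin(2\theta_*)\sin\big(\gamma(\pi-\theta_*)\big)=0 .
\end{equation}
We write $a_k\asymp b_k$ if $a_k/b_k$ stays between two positive constants as $k\to\infty$.

\begin{theorem}\label{main}
The rigid components of the UIPM are almost surely finite. Let $\kk$ be the component of the root vertex, and $L$ the degree of the face of $\kk$ that contains the infinite part of the map. Then
\[
P(L=k)\asymp k^{-1/2-\gamma}.
\]
\end{theorem}

The critical Boltzmann law gives a finite rooted map $\map$ a probability proportional to $12^{-|\map|}$, where $|\map|$ is its number of edges.

\begin{theorem}\label{finite}
Under the critical Boltzmann law, let $\kk$ be the rigid component of the root vertex, and $L_0$ the degree of its root face. Then, for some $c>0$,
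\[
P(L_0=k)\sim c\,k^{-5},\qquad E\big[\,|\kk|\;\big|\;L_0=k\big]\asymp k^{5/2-\gamma}.
\]
\end{theorem}

These exponents differ from those of Bernoulli percolation. On triangulations, for instance, the analogue of $k^{-5}$ is $k^{-10/3}$ \cite{BCM}. The KPZ formula turns $\gamma$ into the Euclidean dimension $25/12-\gamma^2/3=1.8628\ldots$, against $91/48=1.8958\ldots$ for connectivity. This last step is a prediction, which we do not prove. Simulations of the related bar-and-joint model, whose exponents need not be identical, give $1.86\pm0.02$ \cite{JT} and, more recently, about $1.85$ (see \cite{Lu}).

\section{Main tools}\label{tools}

\subsection{Rigid components}

Let $G$ be a finite graph with edge set $E$. For $A\subset E$, let $\operatorname{rk}(A)$ be the largest size of a forest in $A$, and set $c(A)=|A|-2\operatorname{rk}(A)$ and $c(G)=c(E)$. In a minor $(G|B)/A$, this function becomes $F\mapsto c(A\cup F)-c(A)$. Since $c$ is supermodular, it has a smallest maximizer $A_-$ and a largest one $A_+$. They form the principal partition of \cite{KK}.

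By the theorem of Tutte and Nash-Williams \cite{Tu,NW}, $G$ is rigid if and only if every partition of its vertices into $n$ classes is crossed by at least $2(n-1)$ edges. For connected $G$, this means $A_+=E$. We call $G$ \emph{stressed} if $A_-=E$, \emph{balanced} if $A_-=\emptyset$ and $A_+=E$, and \emph{floppy} if $A_+=\emptyset$. If $E\neq\emptyset$, then $c(G)$ is respectively positive, zero and negative.

\begin{lemma}\label{partition}
The pair $(A_-,A_+)$ is the only pair $A\subset B$ such that $G|A$ is stressed, $(G|B)/A$ is balanced and $G/B$ is floppy. The rigid components of $G$ are the connected components of $A_+$.
\end{lemma}

\begin{proof}
The pair $(A_-,A_+)$ has these properties by definition. If $(A,B)$ has them, supermodularity gives, for every $F$,
\[
c(F)\leq c(F\cap A)+\big[c(A\cup(F\cap B))-c(A)\big]+\big[c(F\cup B)-c(B)\big]\leq c(A)=c(B),
\]
and equality requires $A\subset F\subset B$. Hence $(A,B)=(A_-,A_+)$. The components of $A_+$ are rigid. If $F$ is rigid, then $c(F\cup A_+)-c(A_+)\geq c(F)-c(F\cap A_+)\geq0$, so $F\subset A_+$.
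\end{proof}

A function of graphs is \emph{multiplicative} if it is the product of its values on the blocks, and equals $1$ on graphs with no edge. As in \cite{KRS}, set
\[
(f*g)(G)=\sum_{A\subset E}f(G|A)\,g(G/A).
\]
The indicators $f_+,f_0,f_-$ of stressed, balanced and floppy graphs are multiplicative. For a variable $\lambda$, Lemma \ref{partition} gives
\begin{equation}\label{factor}
\lambda^c=(\lambda^cf_+)*f_0*(\lambda^cf_-).
\end{equation}
On connected graphs, $f_+*f_0$ is the indicator of rigidity.

\subsection{Substitution in planar maps}

We work with formal series in $t$ whose coefficients lie in $\mathbb C((x))[\lambda^{\pm1}]$. The parts with negative and nonnegative powers of $x$ are denoted by $[\,\cdot\,]_-$ and $[\,\cdot\,]_+$. A \emph{pair} consists of two such series
\[
D=\sum_{k\geq0}\nu_kx^{-k-1},\qquad U=\sum_{k\geq1}q_kx^{k-1}.
\]

Maps are rooted at a corner, and the map with no edge is allowed. To \emph{decorate} a map, split its root corner in two and write a nonnegative integer in every corner. The \emph{length} of a vertex is the sum of its integers, and the length of a face is its degree plus the sum of its integers. One should picture a vertex of length $k$ as a $k$-gon, to which the edges are attached.

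Give weight $\nu_k$ to vertices of length $k$, weight $q_k$ to faces of length $k$, and an extra weight $f(\map)t^{|\map|}$ to the map, where $f$ is multiplicative. We define two sums over decorated maps.
\begin{itemize}
\item In $D^f(D,U)$, a root face of length $k$ has weight $x^{-k-1}$ instead.
\item In $U^f(D,U)$, a root vertex of length $k$ has weight $x^k$ instead, and the length of the root face is increased by one. The coefficient of $x^{k-1}$ thus counts the ways of filling a $k$-gon with a marked side.
\end{itemize}
Since $D^f=D+O(t)$ and $U^f=U+O(t)$, the rule $\Phi_f:(D,U^f)\mapsto(D^f,U)$ defines a bijection of the set of pairs.

\begin{lemma}\label{burgers}
One has $\Phi_{f*g}=\Phi_g\circ\Phi_f$. Moreover, if $\Phi_{\lambda^c}(D_0,U_0)=(D_1,U_1)$ and $F_i=D_i/\lambda+\lambda U_i$, then $F_1(x+tF_0(x))=F_0(x)$.
\end{lemma}

\begin{proof}
Given $(D,U)$, define $D^\flat=D^f(D,U^\flat)$ and $U^\flat=U^g(D^\flat,U)$ recursively. Consider a map with a set $A$ of edges, weighted by $f(\map|A)g(\map/A)$. When a component of $A$ is contracted, the contents of its different faces meet only at one vertex. The weight therefore factorizes over the components and the regions between them. By induction on the size, $U^\flat$ counts the possible contents of a face of a component, and $D^\flat$ counts components whose inner faces are filled. Decomposing at the region containing the root face gives $D^{f*g}=D^g(D^\flat,U)$. Decomposing at the component of the root vertex gives $U^{f*g}=U^f(D,U^\flat)$. This is the first claim.

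The functions $g_s=s^{|\map|}\lambda^c$ satisfy $g_s*g_{s'}=g_{s+s'}$, so $\Phi_{g_s}$ is a flow. Its generator comes from the two maps with one edge:
\[
\partial_sD=-t\big(\lambda^{-1}DD'+\lambda[DU]_-'\big),\qquad \partial_sU=-t\big(\lambda UU'+\lambda^{-1}[DU]_+'\big).
\]
Hence $F=D/\lambda+\lambda U$ solves $\partial_sF=-tFF'$, and is constant along characteristics.
\end{proof}

The role of the Burgers equation in planar enumeration is classical \cite{Ma}.

\subsection{Counting rigid components}

Given a pair $(D,U)$ and a series $y=x+O(t)$, we write
\[
\Dd=tD(x),\qquad \Uu=tU(y),\qquad P=y+\Dd,\qquad Q=x-\Uu .
\]
Any of $x,y,P,Q$ can serve as the variable, and we indicate it by a superscript.

\begin{proposition}\label{formal}
For every pair $(D_0,U_1)$, there is a unique triple $(D,U,y)$ such that
\begin{align}
[\,y-x+\Uu\,\partial_x\Dd\,]^x_+&=0,& [\,x+\Dd\,\partial_y\Uu\,]^y_-&=0,\label{A}\\
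[\,P-Q\,]^Q_-&=tD_0(Q),& [\,P-Q\,]^P_+&=tU_1(P).\label{B}
\end{align}
Define $R=\sum_kR_kx^{-k-1}$ by
\begin{equation}\label{Rk}
tR_k=\Res\Big(y^k\Dd\,dx-\tfrac k2\,y^{k-1}\Dd^2\,d\Uu\Big).
\end{equation}
Then $R=D^{f_+*f_0}(D_0,U)$ and $U=U^{f_-}(R,U_1)$.
\end{proposition}

\begin{proof}
The four equations determine $[y-x]_+$, $[y-x]_-$, $D$ and $U$ order by order, with $y-x=O(t^2)$. Take them independent of $\lambda$, and set
\[
P_\lambda=y+\Dd/\lambda,\qquad Q_\lambda=x-\lambda\Uu,\qquad (P_\lambda-Q_\lambda)/t=F_0(Q_\lambda)=F_1(P_\lambda).
\]
This defines $F_0$ and $F_1$. Let $\Gamma_i=(\lambda[F_i]_-,[F_i]_+/\lambda)$. By Lemma \ref{burgers}, $\Phi_{\lambda^c}\Gamma_0=\Gamma_1$. Taylor's formula gives
\[
tF_0(x)=\Dd/\lambda+(y-x+\Uu\,\partial_x\Dd)+O(\lambda),\qquad tF_1(y)=\lambda\Uu+(y-x-\Dd\,\partial_y\Uu)+O(1/\lambda).
\]
So \eqref{A} says that $\Gamma_0$ contains no negative power of $\lambda$, and $\Gamma_1$ no positive power. By \eqref{factor},
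\[
\Phi_{f_0}\Phi_{\lambda^cf_+}\Gamma_0=\Phi_{\lambda^cf_-}^{-1}\Gamma_1 .
\]
The left side has no negative power of $\lambda$ and the right side has no positive power. Both are therefore equal to their value at $\lambda=\infty$, which is that of $\Gamma_1$. The second component of this value is $U$. Its first component is $R$, as one sees by extracting the coefficient of $1/\lambda$ in $\Res\big(P_\lambda^{k+1}dQ_\lambda\big)/(k+1)$. It remains to put $\lambda=1$.
\end{proof}

Uniform maps correspond to $D_0=1/x$ and $U_1=1/(1-x)$. From now on, $q_k$ denotes the coefficients of the corresponding $U$. Then
\begin{equation}\label{Rcomb}
R_k=\sum_{\kk}t^{|\kk|}\prod_{\text{inner faces }\varphi}q_{\deg\varphi},
\end{equation}
where the sum is over rigid maps with root face of degree $k$. The number $q_k$ is the total weight of the ways to fill a face of degree $k$ without enlarging the rigid component. In $U^{f_-}(R,U_1)$, each corner of the root vertex contributes a factor $1/(1-x)$. Thus $U(y)$ is a series in $1/(1-y)$ with nonnegative coefficients, and $q_k$ is nondecreasing in $k$.

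We shall also need to linearize the equations. For an infinitesimal variation of $(D,U,y)$, let $\delta\Dd$ and $\delta\Uu$ be the variations at fixed $x$ and at fixed $y$ respectively, and set
\[
V_-=\int\delta\Dd\,dx,\qquad V_+=\int\delta\Uu\,dy,\qquad \Theta=\int(\delta P\,dQ-\delta Q\,dP).
\]
The variation of $P-Q$ is $\partial_Q\Theta$ at fixed $Q$, and $\partial_P\Theta$ at fixed $P$. If $x$ varies by $\delta x$ at fixed $y$, then $d\Theta=\delta\Dd\,dQ+\delta\Uu\,dP-(1+\partial_x\Dd\,\partial_y\Uu)\,\delta x\,dy$. Eliminating $\delta x$, we find that the two expressions in \eqref{A} vary by
\begin{equation}\label{lin}
\partial_x\big(\Theta-V_+-V_-+\Uu\,\delta\Dd\big)\qquad\text{and}\qquad\partial_y\big(V_++V_--\Theta+\Dd\,\delta\Uu\big).
\end{equation}

\section{A boundary value problem for uniform maps}\label{bvp}

\subsection{The equation}

Write $t=g(1-3g)$ with $0<g\leq1/6$, and $\kappa=(1-2g)/(4g)\geq1$. Consider the cubic curve
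\[
w=-\frac{4g}{1-\tau^2},\qquad s=\tau(1-2g+w),\qquad Q=\frac{1+w+s}2,\qquad P=\frac{1-w+s}2 .
\]
At $\tau=-1$, the function $Q$ has a simple zero and $PQ=t$. Also $P(\tau)=1-Q(-\tau)$. Hence this curve satisfies \eqref{B} for uniform maps. For $t=1/12$, it has a cusp at $\tau=0$.

Let $p(\tau)=ds/dw$ be the slope of the tangent. The chord joining the points $\tau$ and $\bar\tau$ has slope
\[
S(\tau)=\frac{\Im s}{\Im w}=1-\frac{|1-\tau|^2(\kappa|1+\tau|^2-1)}{2\Re\tau}.
\]
On the set $\mathcal O=\{\Re\tau>0,\ S\geq0\}$, we have
\begin{equation}\label{region}
|\tau|^2\leq1+2\cos(2\arg\tau),\qquad\text{and so}\quad|\arg\tau|<\pi/3 .
\end{equation}
This set is compact if $t<1/12$. We can write $p-S=G\Im\tau$, where $G$ is real-analytic and does not vanish on $\mathcal O\setminus\{1\}$. Indeed, a line is not tangent to a cubic at two points, and for real $\tau$,
\[
G=ip'=i(1-\tau^2)(\kappa-1+3\kappa\tau^2)/(2\tau^2).
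\]
Since $\Im w\;dS=\Im((p-S)\,dw)$, the gradient of $S$ does not vanish there either.

\bigskip

The unknowns are an interval $I=[r_-,r_+]\subset(0,\infty)$ and an odd function $\tau(z)$, holomorphic outside $\pm I$ and real on the rest of the real axis, with $\tau=2z/(1-2g)+O(1/z)$ at infinity. Values on $\pm I$ are limits from above. Parametrize the two sides of $I$ by $2z=r_++r_-+(r_+-r_-)\cos\varphi$. We require $\tau$ to be a $C^{1,1/4}$ function of $\varphi$ with values in $\mathcal O\setminus\{1\}$, such that $\Im\tau/\sin\varphi$ is bounded below by a positive constant and $\tau(r_-)<1<\tau(r_+)$. On $I$, set $a=-\Im w/\pi$ and $b=-\Im s/\pi$, which are nonnegative. Define
\[
X=z-\int_I\frac{a(z')\,dz'}{z+z'},\qquad Y=z+\int_I\frac{b(z')\,dz'}{z+z'},\qquad Kf(z)=\int_I\frac{f(z')\,dz'}{(z+z')^2},
\]
\[
M=X'=1+Ka,\qquad N=Y'=1-Kb,\qquad \sigma=N/M,\qquad \eps=a/M .
\]
We call $(I,\tau)$ a \emph{solution} if
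\begin{equation}\label{eq}
S(\tau(z))=\sigma(z)\quad\text{for }z\in I,\qquad\text{that is,}\quad b=\eps N .
\end{equation}

By Cauchy's formula, $w=X(z)+X(-z)$ and $s=Y(z)-Y(-z)$. Put
\begin{equation}\label{xy}
x=\frac{1+X+Y}2,\qquad\Dd=\frac{Y-X}2,\qquad y(z)=1-x(-z),\qquad\Uu(z)=\Dd(-z).
\end{equation}
Then $P=y+\Dd$ and $Q=x-\Uu$. Equation \eqref{eq} says that $y+\Uu\,\partial_x\Dd$ has no jump on $I$, and that $x+\Dd\,\partial_y\Uu$ has none on $-I$. This is the analytic form of \eqref{A}.

Here are three properties of solutions.

\medskip
(i) The function $\tau$ preserves the upper half-plane $\mathbb H$, so $\tau'(0)\geq2/(1-2g)$ and $N(0)=s'(0)/2\geq1-1/\kappa$. Hence $\sigma$ is strictly increasing on $(0,\infty)$, with values in $(0,1)$. By \eqref{eq}, $\tau(I)$ is a simple arc. By the argument principle, $\tau$ maps $\mathbb H$ conformally onto $\mathbb H$ minus the two regions lying under the arcs $\tau(\pm I)$.

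(ii) Consider the even function
\begin{equation}\label{J}
J=M(z)N(-z)+N(z)M(-z)=Mw'\,(p(\tau)-\sigma),
\end{equation}
where primes denote derivatives in $z$. It is bounded, and its imaginary part on $I$ is $-\pi Ma\sigma'$. Therefore
\begin{equation}\label{Jint}
J(z)=2-\int_I(Ma\sigma')(z')\,\frac{2z'\,dz'}{z'^2-z^2}.
\end{equation}
The last expression in \eqref{J} gives $J(r_-)>0$. So $J$ is positive on the imaginary axis and on $\mathbb R\setminus\pm I$, and it has no zero.

(iii) Let $\pi\rho_\pm(z)$ and $\pi h_\pm(z)$ be the imaginary parts of $V_\pm$ and of $\Theta$ at $\pm z$, for $z\in I$. By \eqref{lin}, the linearization of \eqref{A} is
\begin{equation}\label{rho}
\rho_+=h_++\eps K\rho_-,\qquad\rho_-=h_-+\eps K\rho_+ ,
\end{equation}
with $V_\pm'(\mp z)=K\rho_\pm(z)$. Since $K(\eps M)=M-1$, the operator $\eps K$ has spectral radius less than $1$.

\subsection{Existence for $t<1/12$}

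\begin{proposition}\label{exist}
There is a solution depending analytically on $t\in(0,1/12)$, for which \eqref{xy} and \eqref{Rk} give the series $U$ and $R_k$ of uniform maps. The residue is taken around $-I$.
\end{proposition}

\begin{proof}
\emph{Small $t$.} Let $j(z)$ be the conformal map from the complement of $I$ to the exterior of the unit disc, with $j=e^{i\varphi}$ on $I$. Write $\tau=2z/(1-2g)+tf(j(z))-tf(j(-z))$, where $f(j)=\sum_{n\geq1}f_nj^{-n}$. We regard \eqref{eq} as an analytic equation in $(r_-,r_+,f)$, with values in the even $C^{1,1/4}$ functions of $\varphi$.

Near $I$, put $z=\frac12+t\tilde z$ and $\tau=1+t\tilde\tau$. Then $1-S=t|\tilde\tau|^2/2+O(t^2)$ and $1-\sigma=2t+O(t^2)$. After division by $t$, the equation at $t=0$ is $|\tilde\tau|=2$. It has the solution $\tilde\tau=2e^{i\varphi}$. The linearization is, up to a constant, $\sum_{n\leq1}c_ne^{in\varphi}\mapsto\sum_{n\leq1}c_n\cos(n-1)\varphi$, which is invertible. We get a solution analytic in $t$ near $0$.

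Its expansion on the circle $|z+\frac12|=\frac12$ solves \eqref{A} and \eqref{B}, so it is the triple of Proposition \ref{formal}. The counting series have nonnegative coefficients. By Pringsheim's theorem, the identification persists as long as the solution can be continued analytically.

\medskip
\emph{Continuation.} The linearization of \eqref{eq} is a Riemann--Hilbert operator with nonvanishing symbol $\nabla S$, plus a compact operator. It is Fredholm, and its index stays $0$ along the branch. Take an element of its kernel. The cubic does not move, so $\Theta$ is constant, and (iii) gives $\delta\Dd=0$. Thus, at fixed $z$, we have $(\delta X,\delta Y)=\phi\cdot(M,N)$ for some function $\phi$. It is holomorphic outside $-I$ because $J\neq0$, and it vanishes at infinity. Moreover,
\[
0=s'\delta w-w'\delta s=(\phi(z)+\phi(-z))J .
\]
Hence $\phi$ is odd, so it is entire, and $\phi=0$. The linearization is therefore invertible, and the branch continues.

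\medskip
\emph{Compactness.} Let $t$ increase to some $t_1<1/12$. The arcs stay in a compact subset of $\{\Re\tau>0\}$. By Koebe's theorems, $r_-$ and $r_+$ stay away from $0$ and $\infty$. Evaluating $w$ at $z=0$ gives $\int_Ia/z=2g$. So $\sigma\leq1/M$ stays away from $1$ on $I$, and so does $\tau$. It follows that $a$ is bounded and $r_+-r_-$ is bounded below.

On $I$, equation \eqref{J} reads
\begin{equation}\label{ode}
\tau'\,\Im\tau=\frac{J}{MG\,\partial_\tau w}.
\end{equation}
By \eqref{Jint}, $J$ is bounded in every $L^n(I)$, $n<\infty$. So $\Im\tau$ is bounded in $C^\nu$ for all $\nu<1/2$. The same then holds for the Cauchy integrals $\tau$ and $J$, and $(\Im\tau)^2$ is bounded in $C^{1,\nu}$. Take a subsequential limit. If $(\Im\tau)^2$ has no double zero on $I$ in the limit, then \eqref{ode} gives convergence in $C^{1,1/4}$ to a solution, and the proof is complete.

Suppose that $z_0\in I$ is a double zero. Then $\Im\tau=O(|z-z_0|^{2/3})$, so $\tau'(z_0+i\eta)=O(\eta^{-1/3})$. Hence $T=p(\tau)-\sigma$ is $O(\eta^{2/3})$ at $z_0+i\eta$. On $I$ we have $T=G\Im\tau$, and $G$ is purely imaginary at $z_0$. On the adjacent real intervals, $T\leq0$ by (ii). So the boundary values of $T$ near $z_0$ lie in a sector of opening less than $3\pi/5$.

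Write $T=T_1T_2$, where $T_1$ is the outer function with the same boundary argument near $z_0$. Then $c\eta^{3/5}\leq|T_1(z_0+i\eta)|\leq C\eta^{-3/5}$, and $1/T_1$ is locally in the Hardy class $H^1$. The function $T_2$ is nonnegative on the real axis, so it extends holomorphically across $z_0$. It vanishes at $z_0$, necessarily to even order. Thus $T=O(\eta^{7/5})$, and $J(z_0+i\eta)=O(\eta^{16/15})$ by \eqref{J}. But \eqref{Jint} gives $|\Im J(z_0+i\eta)|\geq c\eta$, a contradiction.
\end{proof}

\subsection{The value $t=1/12$}

Some bounds hold uniformly as $t\uparrow1/12$. By \eqref{region} and the Poisson formula for $\arg\tau$ (see \eqref{strip} below), $|\tau(i\eta)|\eta^{-1/3}$ is nondecreasing. Hence $|\tau(i\eta)|\leq C\eta^{1/3}$ and $w(i\eta)-w(0)\leq C\eta^{2/3}$ for bounded $\eta$. Inserting this in the Cauchy integrals for $\tau$ and $w$ gives the first two bounds in
\begin{equation}\label{unif}
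K(\Im\tau)(z)\leq Cz^{-2/3},\qquad M(z)\leq Cz^{-1/3},\qquad\int_0^z\eps\leq4z^2\qquad(0<z\leq r_+).
\end{equation}
The third follows from $K(\eps M)\leq M$, since $M$ decreases. Also, $N(0)\geq0$ implies $N(z)\geq1-r_+^2/(z+r_+)^2$. So, away from $z=0$, the arc $\tau(I)$ stays away from $\tau=0$ and $\tau=1$, and the compactness argument applies there.

Take a subsequential limit as $t\uparrow1/12$. We claim that $r_-=0$ in the limit. Otherwise $\tau$ is holomorphic at $0$. Since $s=O(\tau^3)$, we get $N(0)=0$ and $J(0)=0$. This is impossible, as $J$ is nonnegative and strictly decreasing on $(0,r_-)$.

We thus obtain a solution with $I=(0,r_+]$, regular away from $0$. By monotone convergence and \eqref{unif}, it still gives $U$ and $R_k$, with a contour passing through $0$ along the imaginary axis. By \eqref{region}, the arcs lie in the ellipse with semi-axes $\sqrt3$ and $3/\sqrt7$. Comparison with the conformal map of this ellipse gives $3r_+\leq\sqrt3+3/\sqrt7<3$. Since $b\leq a$, we have $x(z)\leq z+\frac12$ for $z\geq0$. Therefore
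\begin{equation}\label{yc}
y_c:=y(0)\geq\tfrac12,\qquad-\tfrac12<y(-z)<y_c\quad\text{for }z\in I .
\end{equation}

\section{The corner at the critical point}\label{corner}

In this section $t=1/12$, and we subtract constants so that $X(0)=Y(0)=0$. Let $\alpha=2\theta_*/\pi=0.839\ldots$

\begin{proposition}\label{angle}
There are $c,\delta_0>0$ such that $\tau(z)=ic\,(-iz)^{\alpha/2}(1+O(|z|^{\delta_0}))$ as $z\to0$ in $\overline{\mathbb H}$. This expansion may be differentiated.
\end{proposition}

\subsection{An exact identity}

Write $z=ie^v$ with $|\Im v|\leq\pi/2$, and denote derivatives in $v$ by dots. We call $\Im v=0$ the \emph{middle line} and $\Im v=\pi/2$ the \emph{edge}. Suppose that $F$ is holomorphic in the strip and real on the middle line, and that $\Im F$ is bounded and equal to $f$ on the edge. By the Poisson formula, $\dot F=\Lambda_0f$ on the middle line and $\dot F=\Lambda f+i\dot f$ on the edge, where
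\begin{equation}\label{strip}
\Lambda_0f(v)=\frac1\pi\int\frac{f(v+\ell)}{\cosh^2\ell}\,d\ell,\qquad\Lambda f(v)=\frac2\pi f(v)+\frac1\pi\int\frac{f(v)-f(v+\ell)}{\sinh^2\ell}\,d\ell .
\end{equation}
Singular integrals are principal values.

Let $\omega=-i\tau$, and let $\theta=2\arg\omega\in[\pi/3,\pi]$ on the edge. On the middle line, $\beta:=2\dot\omega/\omega=\Lambda_0\theta\geq2/3$. Our aim is to prove that $\theta\to\theta_*$ exponentially fast as $v\to-\infty$. Define
\[
Z=\frac{\omega(1+\omega^2)}{p(\tau)+\sigma(-z)}=\frac{\omega(1+\omega^2)M(-z)w'}{J},\qquad H=\frac{-zM(-z)}Z,\qquad\Psi=\frac{3H}{2\omega^2}.
\]
By (ii), $H$ and $\Psi$ have no zero in $\mathbb H$, and they are positive on the middle line. Since $w'=M(z)-M(-z)$,
\begin{equation}\label{key}
2\Re Z=\frac{\beta}{(1+\omega^2)^2\,\Psi}\qquad\text{on the middle line.}
\end{equation}

For $\kappa=1$, one has the factorization
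\[
p-S=\frac{(1-\tau^2)(\tau-\bar\tau)(\tau+2\bar\tau)}{2(\tau+\bar\tau)}.
\]
On $-I$ we have $\sigma(-z)=-S(\tau)$ and $\bar\tau/\tau=-e^{-i\theta}$. Hence $Z$ is a function of $\theta$ alone there:
\begin{equation}\label{edge}
Z=\frac{\tan(\theta/2)}{\frac12-e^{-i\theta}},\qquad\arg H=\chi:=\arg\big(\tfrac12-e^{-i\theta}\big)\in[0,\tfrac\pi2],\qquad\arg\Psi=\psi:=\chi-\theta .
\end{equation}
To check the branch, note that $H\sim-iz/2$ at infinity. So $\arg H=\pi/2$ on $(-\infty,-r_+)$, and it drops to $0$ at the square-root zero $-r_+$. As $H$ has no zero and grows at most polynomially at $0$, its argument is the Poisson integral of these boundary values. We extend $\chi$ and $\psi$ to the whole edge as $\arg H$ and $\arg\Psi$.

\emph{The function $\psi$ vanishes exactly when $\cos\theta=1/4$.} For $\pi/3\leq\theta\leq2\pi/3$, put $u=\frac12-\cos\theta\in[0,1]$. Then
\begin{equation}\label{slopes}
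-\frac{d\psi}{d\theta}=1+\frac{3+2u}{3+4u}\in\Big[\frac{12}7,2\Big],\qquad\frac{d\Re Z}{d\theta}=\frac{u}{(\frac32-u)(\frac34+u)}+\frac{\frac34(\frac12+u)}{(\frac34+u)^2}\geq\frac23 .
\end{equation}
For the last bound, the two terms are at least $\frac23u/(\frac34+u)$ and $\frac12/(\frac34+u)$.

Finally, write $X=X_1+iX_2$ and $Y=Y_1+iY_2$ on the middle line. Then $3X_1=\omega^2/(1+\omega^2)$, $Y_2=\omega X_1$ and $|z|^2J=2(\dot X_1\dot Y_1+\dot X_2\dot Y_2)$. Hence
\begin{equation}\label{Psi}
2(1+\omega^2)^2\Psi=\frac{\dot Y_1}{Y_2}+\frac{3+\omega^2}2\,\frac{\dot X_2}{X_1},\qquad Z=\frac{\dot X_1-i\dot X_2}{2(1+\omega^2)X_1\Psi}.
\end{equation}
The Poisson formula in the right half-plane gives
\begin{equation}\label{conj}
\dot Y_1=\Lambda Y_2,\qquad\dot X_2=e^v+\frac1\pi\int\big(X_1(v+\ell)-X_1(v)\big)\frac{\cosh\ell}{\sinh^2\ell}\,d\ell .
\end{equation}

\subsection{A priori bounds}

\begin{lemma}\label{apriori}
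For $\Re v$ sufficiently negative:
\begin{itemize}
\item[(a)] $\theta\leq0.64\,\pi$;
\item[(b)] $\Psi\geq3/5$ on the middle line;
\item[(c)] $Z$ is bounded between the middle line and the edge, and each derivative of $\theta$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\mu(v)=e^vM(e^v)$. We first show that $\dot\mu\geq\mu/2$ near $-\infty$. The Poisson formula gives $\mu=e^v+\frac1\pi\int\dot X_1(v+\ell)\,d\ell/\cosh\ell$, so
\[
\pi(\dot\mu-\mu/2)\geq\int f(\ell)\dot X_1(v+\ell)\,d\ell,\qquad f(\ell)=\frac{\tanh\ell-1/2}{\cosh\ell}.
\]
Let $\ell_0=\frac12\log3$ be the zero of $f$. We have $f>-0.89$ everywhere, and for $\ell\geq0$,
\[
f(\ell_0+\ell)\geq3^{-1/2}e^{-\ell}(1-e^{-2\ell})(1-\tfrac23e^{-2\ell}).
\]
The function $X_1$ increases from $0$, and $\dot X_1/X_1\geq2/3-o(1)$. The integral divided by $X_1(v+\ell_0)$ is therefore at least
\[
-0.89+\tfrac2{3\sqrt3}\big(3-\tfrac57+\tfrac2{13}\big)-o(1)>0 .
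\]

Applying \eqref{strip} to $\log H$, we obtain $\Lambda\chi\geq\frac12-\frac d{dv}\log|Z|$ on the edge. Here $\log|Z|$ is a decreasing function of $\chi$, smooth for $\chi>0$. Let $\chi_0$ be the lower limit of $\chi$ at $-\infty$. There are points tending to $-\infty$ along which $\chi\to\chi_0$, $\dot\chi\to0$ and $\Lambda\chi\leq2\chi_0/\pi+o(1)$. If $\chi_0>0$, they are obtained by minimizing $\chi$ plus a flat parabola. If $\chi_0=0$, minimize $\chi-\eta v$ on a fixed half-line and let $\eta\downarrow0$; then also $\dot\chi>0$ at these points. In both cases, $2\chi_0/\pi\geq1/2$. Finally, $\chi\geq\pi/4$ means $\sin\theta+\cos\theta\geq1/2$, which implies $\theta<0.636\,\pi$.

\medskip
(b) By (a), $\beta\leq1.3$ near $-\infty$, so $Y_2(v+\ell)\leq Ce^{1.95\ell}Y_2(v)$ for $\ell\geq0$. The derivatives of $\beta$ are bounded by \eqref{strip}. Along any sequence $v\to-\infty$, we may thus assume that $X_1(v+\ell)/X_1(v)$ converges smoothly to a function $\rr(\ell)$ lying between $e^{2\ell/3}$ and $e^{4\ell/3}$. By \eqref{Psi}, \eqref{conj} and Fatou's lemma,
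\[
\liminf2\pi\Psi\geq2+\int\phi(\ell,\rr(\ell))\,d\ell,\qquad\phi(\ell,\rr)=\frac{\frac32(\rr-1)\cosh\ell-\rr^{3/2}+1}{\sinh^2\ell}.
\]
For $\rr=e^{2\ell/3}$, the right side equals $\pi\sqrt3$. Since $\phi$ is concave in $\rr$, it remains to bound the loss $\Delta(\ell)=\phi(\ell,e^{2\ell/3})-\phi(\ell,e^{4\ell/3})$.

For $\ell<0$, we have $\partial_\rr\phi\leq3/(2\sinh|\ell|)$ on an interval of length at most $\frac23e^{\ell}\sinh|\ell|$. So $\Delta\leq e^\ell$. For $\ell>0$, the inequality $\ell\cosh\ell-\sinh\ell\geq\frac{2\ell}3(\cosh\ell-1)$ gives
\[
\Delta=\frac{e^\ell\big(e^\ell-1-3\cosh\ell\,\sinh\frac\ell3\big)}{\sinh^2\ell}\leq\frac{e^\ell(1-\frac{2\ell}3)_+}{1+\cosh\ell}\leq\Big(\frac12+\frac{3\ell}5\Big)\Big(1-\frac{2\ell}3\Big)_+ .
\]
The total loss is at most $1+3/5$, and $(\pi\sqrt3-8/5)/(2\pi)>0.61$.

\medskip
(c) The growth bound on $Y_2$ shows that $\dot Y_1/Y_2$ is bounded. By \eqref{Psi} and (b), $Z$ is then bounded on the middle line. It is bounded on the edge by (a). It is bounded in between by the Phragm\'en--Lindel\"of principle, which applies because $\arg H$ is bounded.

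On the edge, $Z$ takes its values in the simple analytic arc given by \eqref{edge} for $\theta\in[\pi/3,2\pi/3]$. Compose $Z$ with the Green function of the complement of this arc. The result is subharmonic, bounded, and zero on the edge. So $Z$ stays close to the arc in a uniform neighbourhood of the edge. There we can invert \eqref{edge} and use Schwarz reflection. Thus $\theta$ extends to a bounded holomorphic function on a half-strip around the edge.
\end{proof}

\subsection{Derivation of $\theta_*$}

\begin{proof}[Proof of Proposition \ref{angle}]
Let $Z_*$ be the value of $Z$ at $\theta=\theta_*$ in \eqref{edge}, so that $\Re Z_*>0$. Let $v_0<v_1$ be very negative. Integrate $2(Z-Z_*)\dot\Psi/\Psi$ around the rectangle $[v_0,v_1]\times[0,\pi/2]$, and take real parts. By Lemma \ref{apriori}, the vertical sides contribute $O(1)$.

On the edge, $\dot\Psi/\Psi=\Lambda\psi+i\dot\psi$. The term containing $\dot\psi$ is an exact derivative. By \eqref{slopes}, $\Re(Z-Z_*)$ is a function of $\psi$ that vanishes at $0$ and has slope at most $-1/3$. Symmetrizing the singular integral in \eqref{strip}, we see that the integral along the edge is at most
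\[
-\frac4{3\pi}\int_{v_0}^{v_1}\psi^2+O(1).
\]

On the middle line, $\dot\Psi/\Psi=\Lambda_0\psi$ and $\beta-\alpha=\Lambda_0(\theta-\theta_*)$. Let
\[
\mathcal L(\Psi)=\alpha/\Psi+2\Re Z_*\log\Psi+\text{const},
\]
normalized so that its minimum on $(0,\infty)$ is $0$. By \eqref{key}, the integral along the middle line is
\[
\int_{v_0}^{v_1}\frac{\Lambda_0(\theta-\theta_*)\,\Lambda_0\psi}{\Psi}+\mathcal L(\Psi(v_0))-\mathcal L(\Psi(v_1))+O(e^{2v_1/3}).
\]
The operator $\Lambda_0$ has norm $2/\pi$ on $L^2$. Also $1/\Psi\leq5/3$ and $|\theta-\theta_*|\leq\frac7{12}|\psi|$. So the first term is at least $-\frac{35}{9\pi^2}\int_{v_0}^{v_1}\psi^2-O(1)$. Since $\frac{35}{9\pi^2}<\frac4{3\pi}$, we conclude that
\begin{equation}\label{lyap}
c\int_{v_0}^{v_1}\psi^2+\mathcal L(\Psi(v_0))\leq\mathcal L(\Psi(v_1))+O(1).
\end{equation}
Thus $\psi^2$ is integrable at $-\infty$. By Lemma \ref{apriori}(c), $\theta\to\theta_*$.

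\medskip
To obtain a rate, set $\mathcal N(v)^2=e^{v/10}+\int e^{-|\ell|/10}\psi(v+\ell)^2\,d\ell$. We now know that $\beta\to\alpha$. So, near $-\infty$, the integrals in \eqref{conj} divided by $Y_2$ and $X_1$ have integrands $O(e^{-0.15|\ell|})$ at infinity. It follows from \eqref{Psi} that $\Psi$ and $Z$ are within $O(\mathcal N)$ of constants on the middle line. By analyticity, the second constant is $Z_*$. By \eqref{key}, the first is then the minimizer of $\mathcal L$.

The Poisson formula gives $Z-Z_*=O(\mathcal N)$ on horizontal lines between the middle line and the edge. The reflection in Lemma \ref{apriori}(c) extends this to the edge, together with derivatives. So $\psi$, $\dot\psi$ and $\dot\Psi/\Psi$ are $O(\mathcal N)$ too. Apart from the term $O(e^{2v_1/3})$, every error leading to \eqref{lyap} is quadratic in these quantities near $v_0$ or $v_1$. Letting $v_0\to-\infty$, we get
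\[
\int_{-\infty}^v\psi^2\leq C\mathcal N(v)^2 .
\]
Let $\varpi=\min(e^{-\delta v},n)$. Integrating by parts on a fixed negative half-line,
\[
\int\varpi\psi^2\leq C\delta\int\varpi\mathcal N^2+O(1)\leq C'\delta\int\varpi\psi^2+O(1),
\]
uniformly in $n$. For small $\delta$, this gives $\int e^{-\delta v}\psi^2<\infty$. Hence $\theta-\theta_*$ and its derivatives decay exponentially. We conclude by applying \eqref{strip} to $\log\omega$.
\end{proof}

Let us record the consequences. We take $\delta_0$ small, and $\approx$ denotes equality up to a factor $1+O(|z|^{\delta_0})$. From the Cauchy integrals of $a$ and $b$, we get
\begin{equation}\label{asy}
X\approx c_1z^\alpha,\qquad Y\approx c_2z^{3\alpha/2}\quad(|\arg z|\leq\pi),\qquad\eps\approx\frac{\sin\pi\alpha}{\pi\alpha}\,z,
\end{equation}
with $c_1,c_2>0$. There is no linear term in $Y$, because $s=o(z)$.

\section{Critical exponents}\label{exponents}

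\subsection{Perimeters in finite maps}

We use the following remark twice. Consider a series in $1/(1-y)$ with nonnegative coefficients, whose sum is holomorphic along $(-\infty,y_c)$. By Pringsheim's theorem, it converges for $|1-y|>1-y_c$. (Here $y_c<1$, since $U\geq1/(1-y)$ and $U$ stays bounded.) Suppose that the sum is an affine function plus $(c+o(1))(y_c-y)^{\pm3/2}$ in a sector $|\arg(y_c-y)|<\pi/2+\eta$. Then the transfer theorem of \cite{FO} applies, and its Taylor coefficients at $y=0$ are asymptotic to $c'k^{-1\mp3/2}y_c^{-k}$.

By \eqref{xy} and \eqref{asy}, $\Dd$ is an affine function of $x$ plus $(c+o(1))(x-x(0))^{3/2}$, with $c>0$. This holds in every sector of half-opening less than $\pi\alpha$. Since $U(y)=D(1-y)$, we obtain
\begin{equation}\label{qk}
q_k\sim c\,k^{-5/2}y_c^{-k}.
\end{equation}

Next, integrate by parts in \eqref{Rk} and collapse the contour onto $-I$. There $\partial_y\Uu=-\Im x/\Im\Dd$. By \eqref{yc}, up to a term exponentially smaller than $y_c^k$,
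\[
tR_k=\frac k\pi\int_{-I}y^{k-1}\Big(\Im\int_0^z\Dd\,dx-\Re\Dd\,\Im x\Big)dy .
\]
The affine part of $\Dd$ does not contribute to the bracket. As $\arg(x-x(0))\to2\theta_*$, the bracket is asymptotic to a positive multiple of
\[
\big(\tfrac25\sin5\theta_*-\cos3\theta_*\sin2\theta_*\big)(y_c-y)^{5/2}=\tfrac{15}{32}\sin\theta_*\,(y_c-y)^{5/2}.
\]
Hence
\begin{equation}\label{Rasy}
R_k\sim c\,k^{-5/2}y_c^k .
\end{equation}

The maps with $L_0=k$ have total weight $R_kq_{k+1}$: when the root face of $\kk$ is filled, the root corner plays the role of one more side. This proves the first assertion of Theorem \ref{finite}.

\subsection{Derivation of $\gamma$}

Let $E_k$ be the sum \eqref{Rcomb} with an additional factor $|\kk|$.

\begin{proposition}\label{size}
At $t=1/12$, one has $E_k\asymp k^{-\gamma}y_c^k$.
\end{proposition}

\begin{proof}
For $j\geq1$, let $\delta_jR_k$ be the variation of $R_k$ when $D_0$ varies by $x^{-j-1}$ and \emph{$U$ is kept fixed}. It counts decorated rigid maps with one vertex of length $j$. Replace this vertex by a $j$-cycle with doubled edges. The result is a rigid map, from which the original one can be recovered by marking a corner. On the other hand, for $j=1$ we may put the unit of length in any inner corner, and $q_k$ is nondecreasing. Thus
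\begin{equation}\label{compare}
\delta_jR_k\leq C_jE_k,\qquad\delta_1R_k\geq2E_k-kR_k .
\end{equation}
In view of \eqref{Rasy}, it suffices to show that $\delta_jR_k=(c_j+o(1))k^{-\gamma}y_c^k$, with $c_j\neq0$ for some $j$.

\medskip
\emph{Step 1: a linear equation.} First let $t<1/12$. Let $\Omega$ be the upper half $\tau$-plane minus the region under the right arc $\tau(I)$. We look for $\Theta$ meromorphic in $\Omega$ and its mirror image, real on the real axis, and bounded at infinity. Its only pole is at $\tau=-1$, with the principal part of $-tQ^{-j}/j$. Since $\rho_+=0$, equations \eqref{rho} say that $\rho_-=h_-=:h$ and $h_+=-\eps Kh$.

Given a function $\phi$ on $I$, consider the bounded harmonic function on $\Omega$ that equals $\phi(z)$ at $\tau(z)$ and $0$ on the real axis. Let $\Pi\phi(z)$ be its value at $\tau(-z)$. Our equation is then
\begin{equation}\label{heq}
h+\Pi\eps Kh=f .
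\end{equation}
Here $\pi f$ is the trace on the left arc of the harmonic function with the prescribed pole and zero boundary values. In particular, $|f|\leq C\Im\tau$.

The operator $K\Pi$ is symmetric and nonnegative. Indeed, let $u$ be the harmonic function defining $\Pi\phi$. Let $u_0$ be the one with the same boundary values that is instead required to vanish on and under the left arc. Green's formula in the variable $z$ gives
\begin{equation}\label{energy}
\int_I\phi\,K\Pi\phi=\pi\int_\Omega|\nabla(u-u_0)|^2,
\end{equation}
as well as the polarized form of this identity. Applying $K$ to \eqref{heq}, we see that it has a unique solution, with $\int\eps(Kh)^2\leq\int\eps(Kf)^2$.

The arcs depend analytically on $t$, also at $t=0$ after rescaling, and so do the layer potentials that define $\Pi$. Hence $h$ is analytic in $t\in(0,1/12)$ and meromorphic at $0$. By the order-by-order uniqueness in Proposition \ref{formal}, it gives the required variation.

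The function $F=V_--\Theta$ has no jump on $-I$, and $F'(-z)=K\eps Kh(z)$. By \eqref{lin}, varying \eqref{Rk} at fixed $y$ gives
\begin{equation}\label{dR}
t\,\delta_jR_k=-k\Res\big(y^{k-1}(V_-+\Dd\,\partial_yF)\,dy\big)=k\int_Iy(-z)^{k-1}\big(h-(\eps K)^2h\big)\,x'\,dz .
\end{equation}

Now let $t\uparrow1/12$. By \eqref{unif}, $\int\eps(Kf)^2$ stays bounded. By \eqref{energy} and Hardy's inequality, so does $\int h^2\,dz/z$. Thus $Kh=O(1/z)$ uniformly. For a test function $\phi$ supported away from $0$, we have $K\Pi\phi=O(z^{-2/3})$. By symmetry of $K\Pi$ and \eqref{unif}, a neighbourhood of $0$ is uniformly negligible in the tested equation, and it is also negligible in \eqref{dR}. So \eqref{heq} and \eqref{dR} hold at $t=1/12$, for a bounded function $h$.

\medskip
\emph{Step 2: the symbol.} Near $0$, the domain $\Omega$ is asymptotic to a sector of opening $(\pi+\theta_*)/2$. By Proposition \ref{angle} and \eqref{asy}, the operators $\eps K$ and $\Pi$ are asymptotic to scale-invariant operators. These multiply $z^{\alpha n}$ by
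\[
\hat K(n)=\frac{n\sin2\theta_*}{\sin2n\theta_*},\qquad\hat\Pi(n)=\frac{\sin n(\pi-\theta_*)}{\sin n(\pi+\theta_*)}.
\]
The first positive pole of $\hat\Pi$ is $n_0=\pi/(\pi+\theta_*)=0.704\ldots$

On the lines $\Re n=\pm0.9$, we have $|\hat K|\leq\hat K(0.9)<0.63$, since $\hat K$ is the Mellin transform of a positive kernel. On the same lines, $|\hat\Pi|\leq1/|\sin(0.9(\pi+\theta_*))|<1/0.76$. By Rouch\'e's theorem, $(1+\hat K\hat\Pi)\sin n(\pi+\theta_*)$ has three zeros in the strip between them. It is odd, and changes sign between $n_0$ and $0.9$. So the zeros of $1+\hat K\hat\Pi$ in this strip are $\pm\gamma$, with $\gamma\in(n_0,0.9)$ given by \eqref{gamma}, and they are simple.

\medskip
\emph{Step 3: asymptotics.} We follow Kondrat'ev's method for corners \cite{Ko}. Let $\zeta:\Omega\to\mathbb H$ be a conformal map fixing $0$ and $\infty$, viewed as a function of $z$. Straightening the corner and using the Kellogg--Warschawski theorem \cite[Ch.~3]{Po}, we get $\zeta\approx cz^{\alpha n_0}$, together with its derivative.

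Fix $\delta$ much smaller than $\delta_0$. Let $\mathcal E$ be the space of continuous functions on $[0,r_+]$ that vanish at $r_+$ and have the form $c\Im\zeta(-z)+o(z^{\alpha\gamma+2\delta})$, with its natural norm. It contains the sources $f$ of Step 1. By \eqref{energy}, equation \eqref{heq} has, for every $f\in\mathcal E$, a unique solution in $L^2(dz/z)$, which is bounded. We claim that
\begin{equation}\label{hasy}
h=c(f)\,z^{\alpha\gamma}+O(z^{\alpha\gamma+\delta}),
\end{equation}
where $c(\cdot)$ is a continuous linear form on $\mathcal E$.

Suppose that $h=O(z^{\alpha n})$ with $0\leq n<\gamma$. Put $n'=n+\delta_0/\alpha$, and assume $n,n'\neq n_0$. The kernel of $\Pi$ is
\[
\frac{\Im\zeta(-z)\,\zeta'(z')}{\pi|\zeta(-z)-\zeta(z')|^2}\,dz'.
\]
If $n'<n_0$, replacing both operators by their scale-invariant versions changes $\Pi\eps Kh$ by $O(z^{\alpha n'})$. If $n'>n_0$, separate from the kernel the term $\Im\zeta(-z)\zeta'(z')/(\pi\zeta(z')^2)$. The remainder is $O((z/z')^{2\alpha n_0})\,dz'/z'$ for $z<z'$. The change is then a multiple of $\Im\zeta(-z)$ plus $O(z^{\alpha n'})$. When $n>n_0$, the scale-invariant operator is taken with this term removed, which does not alter its symbol. In that case the multiples of $\Im\zeta(-z)$ in \eqref{heq} cancel, because $h=O(z^{\alpha n})$.

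In all cases, let $\hat h(\nu)=\int hz^{-\alpha\nu-1}dz$. Then $(1+\hat K\hat\Pi)\hat h$ extends to $\Re\nu<\min(n',\gamma+2\delta/\alpha)$, with at most a simple pole at $n_0$, where $\hat\Pi$ has a pole too. Since $\hat K\hat\Pi$ decays exponentially on vertical lines, Mellin inversion improves the pointwise bound on $h$ accordingly. After finitely many steps we cross the simple zero $\gamma$, which proves \eqref{hasy}.

Insert \eqref{hasy} in \eqref{dR}. Using \eqref{yc} and $0<\hat K(\gamma)<1$, we find $\delta_jR_k=(c_j+o(1))k^{-\gamma}y_c^k$, where $c_j$ is a positive multiple of $c(f)$.

\medskip
\emph{Step 4: some $c_j$ is nonzero.} The form $c(\cdot)$ is not zero, since $h=z^{\alpha\gamma}(r_+-z)$ solves \eqref{heq} for some $f\in\mathcal E$. It remains to see that the sources of Step 1 span a dense subspace of $\mathcal E$. Let $\zeta_1$ be the image of $\tau=-1$. This span consists of the imaginary parts of real polynomials in $1/(\zeta-\zeta_1)$.

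Take $f$ smooth, with compact support in $(0,r_+)$. In the $\zeta$-plane, the left arc and its mirror image form a Jordan curve around $\zeta_1$. Write $f=\Im F$, where $F$ is holomorphic outside this curve, real on the real axis, and zero at $0$. The exterior angle at $0$ is $2\pi\alpha n_0$, so $F=O(z)$. Hence $F_\eta=F\zeta/(\zeta+\eta)$ satisfies $\Im F_\eta\to f$ in $\mathcal E$ as $\eta\downarrow0$. The function $F_\eta(\zeta-\zeta_1)^2/\zeta^2$ is continuous up to the curve. By Mergelyan's theorem, it is a uniform limit of polynomials in $1/(\zeta-\zeta_1)$. Since $2n_0>\gamma$, multiplying back by $\zeta^2/(\zeta-\zeta_1)^2$ gives approximation in $\mathcal E$.
\end{proof}

The conditional mean in Theorem \ref{finite} is $E_k/R_k$, so that theorem is proved.

\subsection{Rigid components of the UIPM}

We reach the UIPM by marking a face of large degree, in the spirit of \cite{Bu}. For $5/6<\xi\leq1$, let $P_\xi$ be the law on rooted maps with a marked face that is proportional to $12^{-|\map|}\,n\,\xi^{-n-1}$, where $n$ is the degree of the marked face. Marking corresponds to the variation $\delta U_1=(\xi-x)^{-2}$, $\delta D_0=0$. Let $\delta U=\sum_k\delta q_ky^{k-1}$ be the resulting variation of $U$. Like $U$, it is a series in $1/(1-y)$ with nonnegative coefficients.

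\begin{lemma}\label{marked}
There are constants $c_\xi$, tending to infinity as $\xi\downarrow5/6$, such that $\delta q_k/c_\xi\to q_k^\infty$ and
\[
q_k^\infty\sim c\,k^{1/2}y_c^{-k},\qquad\sum_{k\leq n}\delta q_k\,y_c^k\leq Cc_\xi\,n^{3/2}.
\]
\end{lemma}

\begin{proof}
At $t=1/12$, we have $\hat K(-1/2)=1/4$ and $a-\eps Ka=\eps$. So for large $C$, the function $V=z^{-\alpha/2}+Ca$ satisfies $V-\eps KV\geq cz^{-\alpha/2}$ on $I$. Hence
\begin{equation}\label{neumann}
\sum_{n\geq0}(\eps K)^nz^{-\alpha/2}\leq Cz^{-\alpha/2}.
\end{equation}
In particular $(\eps K)^na\to0$. Iterating $M=1+K(\eps M)$, we obtain $\int\sum_n(\eps K)^nh=\int hM$ for $h\geq0$. This identity also holds for $t<1/12$, by (iii).

Consider first $\delta U_1=(1-x)^{-j-1}$ with $j\geq1$. Then $\Theta$ is the principal part at $\tau=1$ of $t(1-P)^{-j}/j$, and $|h_\pm|\leq C\Im\tau$. For $t<1/12$, the variation is given by the Neumann series solving \eqref{rho}; the identification is the same as in Step 1 above. As $t\uparrow1/12$, each term converges in $L^1$ by \eqref{unif}. The last identity, applied to $h=\Im\tau$, shows that the tails of the series are uniformly small. So the Neumann series gives the variation at $t=1/12$ too.

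We sum over $j$ for $\xi$ near $1$, and continue in $\xi$ by Pringsheim's theorem. The result holds for $\delta U_1=(\xi-x)^{-2}$, with
\[
\Theta=\frac{c_\xi}{\tau_\xi-\tau},\qquad P(\tau_\xi)=\xi,\quad0<\tau_\xi\leq1,\qquad c_\xi=\frac t{\partial_\tau P(\tau_\xi)}.
\]
As $\xi\downarrow5/6$, we have $\tau_\xi\to0$ and $c_\xi\to\infty$. The arcs leave $0$ nontangentially. So $0\leq h_\pm/c_\xi\leq Cz^{-\alpha/2}$, and $h_\pm/c_\xi\to h_\infty=\Im(-1/\tau)/\pi$. By \eqref{neumann}, $\rho_+/c_\xi$ is at most $Cz^{-\alpha/2}$, and converges to a solution of $\rho=h_\infty+\eps K\rho$. Taking upper and lower limits of $\rho/h_\infty$ at $0$ gives $\rho\sim\frac43h_\infty\sim cz^{-\alpha/2}$.

At $y=1-x(z)$, we have $t\,\delta U=K\rho_+/x'$. Therefore $\delta U/c_\xi\leq C(y_c-y)^{-3/2}$ on $[0,y_c)$, which gives the uniform bound. The limit of $\delta U/c_\xi$ is asymptotic to $c(y_c-y)^{-3/2}$ in sectors, and the transfer theorem gives $q_k^\infty$.
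\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under $P_\xi$, let $\kk$ be the rigid component of the root, and $L$ the degree of the face of $\kk$ that contains the marked face. Re-rooting $\kk$ in that face shows that $\{L=k\}$ has weight $2E_k\,\delta q_k/k$ for $k\geq1$. For $k=0$, the weight is $\delta q_1$.

By Proposition \ref{size} and Lemma \ref{marked}, the weight of $\{L>n\}$ is at most $Cc_\xi n^{1/2-\gamma}$. Since $\gamma>1/2$, the total weight is asymptotic to a positive multiple of $c_\xi$. The law of $L$ therefore converges, and
\begin{equation}\label{limit}
\lim_{\xi\downarrow5/6}P_\xi(L=k)=c\,\frac{E_k\,q_k^\infty}k\asymp k^{-1/2-\gamma}.
\end{equation}
Given $L$, the law of $\kk$ does not depend on $\xi$. So $\kk$ converges in law to a finite map.

\medskip
We now show that $P_\xi$ converges locally to the UIPM. Pass to quadrangulations as in \cite[Section 2.2]{MN}, so that the marked face becomes a marked vertex. The maps whose root face is the marked one have bounded total weight. Indeed, the series $D_1$ counting maps by root face degree satisfies $tD_1(P)=P-Q-t/(1-P)$, and has a finite derivative at $P=5/6$. By re-rooting, the probability that the marked vertex belongs to any given finite rooted submap tends to $0$.

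Let $\mathbf q$ be a rooted quadrangulation with $n$ faces and one simple hole of perimeter $2p$. The probability of seeing $\mathbf q$, with the marked vertex inside the hole, has the form $12^{-n}C_p^\xi$, with $C_1^\xi\to1$. For the uniform infinite quadrangulation, the corresponding probability is $12^{-n}C_p/C_1$, in the notation of \cite{MN}. The probabilities of the peeling steps in \cite[Section 3]{MN} add up to one, and this identity expresses $C_{p+1}$ linearly in terms of $C_1,\ldots,C_p$. The numbers $C_p^\xi$ satisfy the same identity up to $o(1)$. By induction, $C_p^\xi\to C_p/C_1$. Peeling towards the marked vertex, always at a boundary edge closest to the root, thus converges in law to the same peeling of the infinite quadrangulation. This proves local convergence, with the marked face lying beyond any fixed number of peeling steps.

In a joint limit, $\kk$ is a finite rigid subgraph of the UIPM. It contains every finite rigid subgraph through the root vertex, so it is the rigid component of that vertex. The face of $\kk$ containing the marked face becomes the one containing infinity. So \eqref{limit} is the law of $L$ in the UIPM. Finally, the UIPM is a local limit of uniformly rooted maps, so the finiteness of the component of the root implies that of all components.
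\end{proof}

\end{document}
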